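\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title{Tucker and Tensor-Train Approximation\\ Have a Sharp Computational Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
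We determine how well a tensor can be approximated in polynomial time in the Tucker and tensor-train formats. The standard algorithms, HOSVD and TT-SVD, lose a factor proportional to the order of the tensor in squared error. We show that this loss is avoidable. One sweep of singular value decompositions, with singular values shrunk instead of cut off, returns a tensor of ranks at most $R$ whose squared error is at most $(R+1)/(R+1-r)$ times the best possible with ranks $r$. This holds in every order and every tree format. Ranks enlarged by a factor $c>1$ therefore give the factor $c/(c-1)$, and we prove that every smaller factor is NP-hard, for both Tucker and tensor-train approximation. If the ranks may not be enlarged, the best factor for Tucker ranks $r\ge3$ lies between $r-1$ and $r+1$ unless $\mathit{P}=\mathit{NP}$. Finally, for each fixed order $d\ge 3$ and no enlargement, the classical factors $d$ and $d-1$ are optimal under the Small-Set Expansion Hypothesis.
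\end{abstract}

\section{Introduction}

Large matrices are compressed by truncating the singular value decomposition, and the Eckart--Young theorem says that nothing better can be done. Large tensors are compressed in much the same way. One fixes several ways of unfolding the tensor into a matrix and looks for a nearby tensor all of whose unfoldings have low rank. This is the Tucker model of data analysis, the tensor-train and hierarchical models of high-dimensional numerical analysis, and the matrix product states of quantum physics.

For tensors there is no Eckart--Young theorem. Hillar and Lim \cite{HL} proved that finding a best approximation is NP-hard already for $3$-tensors with all ranks equal to one, and they proposed tensor problems as a place to see the boundary between tractable and intractable computation. Their theorem leaves open where that boundary lies for a user who will accept a somewhat larger error, somewhat larger ranks, or both. In this paper we locate it for the Tucker and tensor-train formats. The answer requires a new algorithm as well as new hardness results, because the algorithms in common use do not reach the boundary. Table~\ref{tab} summarizes our results.

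\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\caption{Approximability of Low-Rank Tensor Problems}\label{tab}
\medskip
\small
\begin{tabular}{l|l|l}
\textbf{Problem} & \textbf{Achievable factor} & \textbf{Hard below}\\ \hline
Any tree format, ranks $R$ against $r$ & $\frac{R+1}{R+1-r}$ (Theorem~\ref{thm:alg}) & \\ \hline
Tucker, ranks $cr$ against $r$ & $\frac{c}{c-1}$ (Theorem~\ref{thm:threshold}) & $\frac{c}{c-1}$ (Theorem~\ref{thm:threshold})\\ \hline
Tensor train, ranks $cr$ against $r$ & $\frac{c}{c-1}$ (Theorem~\ref{thm:threshold}) & $\frac{c}{c-1}$ (Theorem~\ref{thm:threshold})\\ \hline
Tucker, ranks exactly $r$ & $r+1$ (Theorem~\ref{thm:alg}) & $r-1$ (Theorem~\ref{thm:exact})\\ \hline
Tensor train, ranks exactly $r$ & $r+1$ (Theorem~\ref{thm:alg}) & any constant (Theorem~\ref{thm:exact})\\ \hline\hline
Tucker, fixed order $d$, exact ranks & $d$ \cite{DDV} & $d$ (Theorem~\ref{thm:fixed})\\ \hline
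Tensor train, fixed order $d$, exact ranks & $d-1$ \cite{OT,Ose} & $d-1$ (Theorem~\ref{thm:fixed})\\ \hline
\end{tabular}

\medskip
\parbox{0.92\textwidth}{\footnotesize \emph{Note:} All factors refer to squared Frobenius error. Above the double line the order is part of the input and ``hard'' means NP-hard. Below it, hardness assumes Hypothesis~\ref{hyp:sse}.}
\end{table}

\subsection{Tensors and Formats}

A \emph{tensor of order $d$} is an element $\cA\in\R^{n_1}\otimes\dots\otimes\R^{n_d}$, and the $d$ factors are its \emph{modes}. We write $\|\cdot\|$ for the Frobenius norm and $\be_i$ for standard basis vectors. For a nonempty proper subset $\alpha\subset\{1,\dots,d\}$, the \emph{unfolding} $\cA_\alpha$ is the matrix whose rows are indexed by the modes in $\alpha$ and whose columns are indexed by the remaining modes.

A \emph{tree format} is a family $\mathcal{F}$ of such subsets, any two of which are nested or disjoint. There are three standard examples.
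\begin{itemize}
\item The \emph{Tucker} format consists of the $d$ singletons.
\item The \emph{tensor-train} format consists of the $d-1$ sets $\{1,\dots,l\}$ with $l<d$.
\item The \emph{hierarchical Tucker} format consists of the nonroot nodes of a binary tree with leaves $1,\dots,d$ \cite{HK,Gra}.
\end{itemize}
Given positive integers $\mathbf{r}=(r_\alpha)_{\alpha\in\mathcal{F}}$, the \emph{optimal error} is
\[
E_{\mathbf r}(\cA):=\min\bigl\{\|\cA-\cB\|^2 : \rank \cB_\alpha\le r_\alpha\text{ for all }\alpha\in\mathcal{F}\bigr\}.
\]
The minimum exists because the constraints are closed. When all $r_\alpha$ equal $r$ we write $E_r(\cA)$.

\subsection{Quasi-Optimal Truncation}

The usual way to approximate $\cA$ is to truncate the singular value decomposition of each unfolding, either independently or in turn. For the Tucker format this is the HOSVD \cite{DDV} or its sequential variant \cite{VVM}, with squared error at most $d\cdot E_{\mathbf r}(\cA)$. For tensor trains it is the TT-SVD, with factor $d-1$ \cite{OT,Ose}; a related estimate for matrix product states appears in \cite{VC}. For the hierarchical format the factor is $2d-3$ \cite{Gra}. Fahrbach and Ghadiri \cite{FG} showed that the HOSVD, its sequential variant, and higher-order orthogonal iteration can all lose essentially the full factor $d$. Their examples concern these three algorithms and do not constrain others.

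One may also let the output have larger ranks than the tensors it competes with. Mahankali, Woodruff, and Zhang \cite{MWZ} obtain the factor $1+\varepsilon$ for tensor trains and tree networks in this way, with ranks that grow with $d$. We know of no earlier polynomial-time guarantee in which the error factor and the ranks are both independent of the order. The next example shows that truncation has no such guarantee.

\begin{example}[Larger ranks do not rescue truncation]\label{ex:trunc}
Fix $R\ge2$ and $d=2p$. For small $\eta>0$, let
\[
\cA=(\be_0\otimes\be_0+\eta\,\be_1\otimes\be_1)^{\otimes p}+2\eta\sum_{i=2}^{R}\be_i^{\otimes d}.
\]
The first summand has Tucker and tensor-train ranks at most $2$, so $E_2(\cA)\le4(R-1)\eta^2$. Now truncate to ranks $R$. Each unfolding of rank $R+1$ that the HOSVD or TT-SVD meets has its smallest singular value, about $\eta$, on the term involving $\be_1$. Both algorithms therefore return $\be_0^{\otimes d}+2\eta\sum_{i\ge2}\be_i^{\otimes d}$, with squared error $(1+\eta^2)^p-1\ge p\eta^2$. This is at least $\frac{d}{8(R-1)}E_2(\cA)$. The same $R-1$ stray terms survive every step and displace a new part of the first summand each time. \qed
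\end{example}

\subsection{Model of Computation}

As in \cite{HL}, inputs are rational and time is counted in bit operations on a Turing machine. A tensor is given either \emph{densely}, as a full array, or \emph{in train form}, as rational matrices $C_l(i)$ with
\[
a_{i_1\cdots i_d}=C_1(i_1)\,C_2(i_2)\cdots C_d(i_d).
\]
The second representation is the usual one in high order, where the task is to reduce the ranks of a tensor that is already compressed. A list of $N$ nonzero entries converts to train form with matrices of size at most $N$. Our hardness results concern the following problem.

\begin{problem}[Gap approximation]\label{prob:gap}
Fix the Tucker or the tensor-train format and rational numbers $c,\gamma\ge1$. Given $\cA$, a positive integer $r$, and a rational $\tau>0$, distinguish
\[
E_r(\cA)\le\tau\qquad\text{from}\qquad E_{\lfloor cr\rfloor}(\cA)>\gamma\tau .
\]
\end{problem}

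An algorithm that finds a tensor of ranks at most $cr$ with squared error at most $\gamma E_r(\cA)$ solves Problem~\ref{prob:gap}: compare its error with $\gamma\tau$.

\subsection{Approximation Without Loss in the Order}

Our first result is an algorithm. It sweeps through the unfoldings as the sequential HOSVD and TT-SVD do. At each step it also subtracts the first discarded squared singular value from all the retained ones.

\begin{theorem}\label{thm:alg}
Let $\mathcal{F}$ be a tree format and $\mathbf R=(R_\alpha)$ a family of positive integers. With one singular value decomposition for each $\alpha\in\mathcal{F}$, one can compute from $\cA$ a tensor $\cB$ such that $\rank\cB_\alpha\le R_\alpha$ for all $\alpha$ and
\begin{equation}\label{eq:main}
\|\cA-\cB\|^2\le\Bigl(\max_{\alpha\in\mathcal{F}}\frac{R_\alpha+1}{R_\alpha+1-r_\alpha}\Bigr)E_{\mathbf r}(\cA)\qquad\text{for every }\mathbf r\le\mathbf R .
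\end{equation}
On a Turing machine the same bound, multiplied by $1+\varepsilon$, is achieved in time polynomial in the input size and $\log(1/\varepsilon)$. This holds for dense input in every tree format, and for input in train form in the Tucker and tensor-train formats.
\end{theorem}

Thus doubling the ranks gives the factor $2$, and ranks $\lfloor r+r/\varepsilon\rfloor$ give $1+\varepsilon$, however large the order is. Keeping the ranks at $r$ gives $r+1$. In the Tucker format, ranks equal to one describe the outer products, so the problem shown NP-hard in \cite{HL} has the following approximation.

\begin{corollary}
In every order, one sweep finds an outer product whose distance from $\cA$ is at most $\sqrt2$ times that of a best rank-$1$ approximation.
\end{corollary}

The shrinking step is not ours. It is the step of Liberty's Frequent Directions algorithm for sketching a matrix whose rows arrive in a stream \cite{Lib}, which descends from the frequency counter of Misra and Gries \cite{MG}. Relative error bounds of the shape \eqref{eq:main} are known in that matrix setting \cite{GP,GLPW}. A different shrinkage, soft thresholding, was applied to hierarchical tensors by Bachmayr and Schneider \cite{BS}. What we add is a way to charge the losses at \emph{different} unfoldings to a single optimal error, in the manner of the local-ratio method for vertex cover \cite{BE}, and a way to recover an approximation from the shrunken tensor.

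\subsection{NP-hardness}

The constant in Theorem~\ref{thm:alg} marks the boundary of tractability.

\begin{theorem}\label{thm:threshold}
Let $c>1$ and $\gamma\ge1$ be rational, and let the input be in train form. In both the Tucker and the tensor-train format, Problem~\ref{prob:gap} is solvable in polynomial time if $\gamma\ge c/(c-1)$ and is NP-hard if $\gamma<c/(c-1)$.
\end{theorem}

Put differently, the factor $1+\varepsilon$ in squared error can be had with ranks enlarged by $1+1/\varepsilon$, and with no smaller constant enlargement unless $\mathit{P}=\mathit{NP}$. Without enlargement we have the following.

\begin{theorem}\label{thm:exact}
Let $c=1$ and let the input be in train form. In both formats, Problem~\ref{prob:gap} is NP-hard for every $\gamma$. In the Tucker format it is NP-hard for each fixed $r\ge3$ and each $\gamma<r-1$, even for tensors with entries in $\{0,1\}$ and $r+1$ coordinates in each mode.
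\end{theorem}

\subsection{Tensors of Fixed Order}

The tensors in these reductions have unbounded order. For fixed order and exact ranks the classical factors are themselves constants, and one may ask whether they can be lowered. We show that they cannot, assuming the Small-Set Expansion Hypothesis of Raghavendra and Steurer \cite{RS}, recalled in Section~\ref{sec:fixed}.

\begin{theorem}\label{thm:fixed}
Assume Hypothesis~\ref{hyp:sse}. Fix $d\ge3$ and $c=1$. For dense tensors of order $d$ with entries in $\{0,1\}$, Problem~\ref{prob:gap} is NP-hard in the Tucker format for every $\gamma<d$, and in the tensor-train format for every $\gamma<d-1$.
\end{theorem}

\subsection{What Is Not Proved}

Theorem~\ref{thm:fixed} is the only result here that needs an assumption beyond $\mathit{P}\ne\mathit{NP}$. Our results concern ranks of unfoldings. We do not settle two other approximation questions that grow out of \cite{HL}: whether the spectral norm of a $3$-tensor is NP-hard to approximate within a constant factor, and whether its rank is NP-hard to approximate within every constant factor. See \cite{HM} and \cite{Swe} for partial results on these.

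\section{Shrinking is quasi-optimal in every order}\label{sec:alg}

If $W$ is a linear map defined on the tensor product of the modes in $\alpha$, we write $W\cX$ for the tensor with unfolding $W\cX_\alpha$. Its modes are those of the target of $W$, which take the place of $\alpha$, together with the modes outside $\alpha$.

\begin{lemma}\label{lem:mono}
If $\beta$ contains $\alpha$ or is disjoint from $\alpha$, then $\rank(W\cX)_\beta\le\rank\cX_\beta$.
\end{lemma}

\begin{proof}
The matrix $\cX_\beta$ is multiplied by $W\otimes I$ on the left in the first case, and by its transpose on the right in the second.
\end{proof}

\begin{definition}
Let $X=\sum_i\sigma_i\mathbf u_i\mathbf v_i^\top$ be a singular value decomposition with $\sigma_1\ge\sigma_2\ge\dots>0$. Set $\lambda=\sigma_{R+1}^2$, or $\lambda=0$ if $\rank X\le R$. The \emph{shrinking map} of $X$ at rank $R$ is the matrix $W$ with rows
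\[
\sqrt{1-\lambda/\sigma_i^2}\;\mathbf u_i^\top,\qquad i=1,\dots,\min(R,\rank X).
\]
If $X=0$ we take $W$ to be a single zero row.
\end{definition}

The map $W$ is a contraction. What it removes from $X$ is spread over at least $R+1$ directions, and so no $r$ directions hold much of it.

\begin{lemma}\label{lem:flat}
Let $W$ be the shrinking map of $X$ at rank $R$, and let $D=X^\top(I-W^\top W)X$. Every orthogonal projection $\Pi$ of rank at most $r$ satisfies
\[
\tr(D\Pi)\le\frac{r}{R+1}\tr D .
\]
\end{lemma}

\begin{proof}
We have $D=\sum_i\min(\sigma_i^2,\lambda)\,\mathbf v_i\mathbf v_i^\top$. Hence $\tr(D\Pi)\le r\lambda$ and $\tr D\ge(R+1)\lambda$.
\end{proof}

Here is the algorithm. List the format as $\alpha_1,\dots,\alpha_m$ in order of nondecreasing size, and write $R_j$ and $r_j$ for the ranks at $\alpha_j$.

\begin{quote}
\textbf{Shrinking sweep.} Set $\cX^{(0)}=\cA$. For $j=1,\dots,m$, let $W_j$ be the shrinking map of $\cX^{(j-1)}_{\alpha_j}$ at rank $R_j$, and set $\cX^{(j)}=W_j\cX^{(j-1)}$. Return
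\[
\cB=W_1^\top W_2^\top\cdots W_m^\top\cX^{(m)}.
\]
\end{quote}

Step $j$ replaces the modes in $\alpha_j$ by one mode of dimension at most $R_j$. Each later set contains $\alpha_j$ or is disjoint from it, so it still names a set of modes. The matrices $W_j^\top$ and the core $\cX^{(m)}$ represent $\cB$ as a tree network, and $\cB$ need never be expanded.

The analysis follows the distance from $\cX^{(j)}$ to the tensors that satisfy the constraints not yet visited:
\[
\phi_j:=\min\bigl\{\|\cX^{(j)}-\cY\|^2:\rank\cY_{\alpha_i}\le r_i\text{ for all }i>j\bigr\}.
\]
Then $\phi_0=E_{\mathbf r}(\cA)$ and $\phi_m=0$. In the next two lemmas the $W_j$ may be arbitrary contractions with at most $R_j$ rows.

\begin{lemma}\label{lem:step}
Let $X=\cX^{(j-1)}_{\alpha_j}$ and $D_j=X^\top(I-W_j^\top W_j)X$. There is an orthogonal projection $\Pi$ of rank at most $r_j$ such that
\[
\phi_j\le\phi_{j-1}-\tr D_j+\tr(D_j\Pi).
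\]
\end{lemma}

\begin{proof}
Let $\cY$ attain $\phi_{j-1}$, and put $Y=\cY_{\alpha_j}$. Let $\Pi=Y^{+}Y$ be the orthogonal projection onto the row space of $Y$, which has dimension at most $r_j$. Since $Y(I-\Pi)=0$,
\[
\|X(I-\Pi)\|^2=\|(X-Y)(I-\Pi)\|^2\le\phi_{j-1}.
\]
The tensor with unfolding $W_jX\Pi=(W_jXY^{+})\,Y$ is obtained from $\cY$ by a linear map on the modes in $\alpha_j$. By Lemma~\ref{lem:mono} it satisfies the constraints with index $i>j$, so it competes in the definition of $\phi_j$. Therefore
\[
\phi_j\le\|W_jX(I-\Pi)\|^2=\|X(I-\Pi)\|^2-\tr\bigl(D_j(I-\Pi)\bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:output}
The output satisfies $\rank\cB_{\alpha_j}\le R_j$ for all $j$, and $\|\cA-\cB\|^2\le\sum_j\tr D_j$.
\end{lemma}

\begin{proof}
The tensor $W_j^\top\cdots W_m^\top\cX^{(m)}$ has rank at most $R_j$ at $\alpha_j$, because $W_j^\top$ has at most $R_j$ columns. Each remaining map $W_i^\top$, $i<j$, acts inside $\alpha_j$ or outside it, and by Lemma~\ref{lem:mono} it does not raise this rank.

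The composition $K=W_m\cdots W_1$ is a contraction, and $\cB=K^\top K\cA$. Hence
\[
\|\cA-\cB\|^2=\|\cA\|^2-2\|K\cA\|^2+\|K^\top K\cA\|^2\le\|\cA\|^2-\|K\cA\|^2 .
\]
The right side equals $\sum_j\tr D_j$, since $\tr D_j=\|\cX^{(j-1)}\|^2-\|\cX^{(j)}\|^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Let $\Gamma$ denote the maximum in \eqref{eq:main}. By Lemmas~\ref{lem:flat} and~\ref{lem:step},
\begin{equation}\label{eq:drop}
\phi_{j-1}-\phi_j\ge\Bigl(1-\frac{r_j}{R_j+1}\Bigr)\tr D_j\ge\frac{\tr D_j}{\Gamma}.
\end{equation}
Summing over $j$ gives $\sum_j\tr D_j\le\Gamma E_{\mathbf r}(\cA)$, and Lemma~\ref{lem:output} finishes the proof. The algorithm does not use $\mathbf r$, so the bound holds for all $\mathbf r\le\mathbf R$ at once.
\end{proof}

On the tensor of Example~\ref{ex:trunc}, the stray terms lose about $\eta^2$ each at every step that discards something. They are used up after a few such steps, and the rest of the sweep is exact.

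\section{Shrinking runs in polynomial time}\label{sec:bits}

We now account for rounding and for the size of the intermediate objects.

\begin{proof}[Proof of the remainder of Theorem~\ref{thm:alg}]
The map $W_j$ depends only on the Gram matrix $XX^\top$ of the current unfolding. For dense input this matrix has polynomial size. For input in train form, every $\cX^{(j)}$ is again in train form with no larger inner dimensions. Indeed, in the Tucker format $W_j$ acts on the free index of one factor, and in the tensor-train format it acts on the product of the first two factors. The Gram matrix then has polynomial size and is computed exactly by contracting the train with itself.

An orthonormal eigenbasis of a rational symmetric matrix, and its eigenvalues, can be computed to any precision in time polynomial in the size of the matrix and the number of bits required. So for any $\eta>0$ we can compute a contraction $\widetilde W$ with dyadic entries and at most $R_j$ rows such that $\widetilde W^\top\widetilde W$ is within $\eta$ of $W_j^\top W_j$ in operator norm: round $W_j$ and scale it down slightly. Its entries have $O(\log(1/\eta)+\log(\text{size of }W_j))$ bits. We use $\widetilde W$ in place of $W_j$ and continue with the resulting rational tensor. Bit lengths grow additively from step to step and remain polynomial.

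The replacement changes $D_j$ by at most $\eta\|\cA\|^2$ in trace norm. Thus Lemma~\ref{lem:flat} holds with an additional term $2\eta\|\cA\|^2$, and Lemmas~\ref{lem:step} and~\ref{lem:output} hold unchanged. Summing as in \eqref{eq:drop} gives
\[
\|\cA-\cB\|^2\le\Gamma\bigl(E_{\mathbf r}(\cA)+2m\eta\|\cA\|^2\bigr).
\]

It remains to choose $\eta$. The nonzero squared singular values of each $\cA_\alpha$ are the nonzero eigenvalues of a rational matrix of polynomial bit size. This matrix is $\cA_\alpha\cA_\alpha^\top$, except in the tensor-train format with input in train form, where we take the product of the Gram matrices of the left and right parts of the train. We can therefore compute all the ranks of $\cA$ exactly, and we return $\cA$ itself if they are at most $\mathbf R$. Otherwise $E_{\mathbf r}(\cA)$ is at least the smallest nonzero squared singular value of some unfolding, which is at least $2^{-L}$ for some $L$ polynomial in the input size. Any $\eta\le\varepsilon2^{-L}/(2m\|\cA\|^2)$ now suffices.
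\end{proof}

This also proves the positive half of Theorem~\ref{thm:threshold}. With $R=\lfloor cr\rfloor$, the difference $R+1-cr$ is at least the reciprocal of the denominator of $c$. Hence $(R+1)/(R+1-r)$ is smaller than $c/(c-1)$ by $\Omega(1/r)$, which leaves room for the factor $1+\varepsilon$. The error of the output is computed exactly by contraction.

\section{Tucker approximation below the threshold is NP-hard}\label{sec:tucker}

We reduce from covering problems. A hypergraph is \emph{$K$-uniform} if each edge has $K$ vertices. An \emph{$s$-cover} is a set of vertices that meets every edge at least $s$ times, and a \emph{cover} is a $1$-cover.

\begin{problem}[Gap cover with parameters $K,s,\beta,\varepsilon$]\label{prob:cover}
Given a $K$-uniform hypergraph on $N$ vertices, distinguish the following cases.
\begin{itemize}
\item[] \textsc{yes}: some $s$-cover has at most $\beta N$ vertices.
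\item[] \textsc{no}: every cover has at least $(1-\varepsilon)N$ vertices.
\end{itemize}
\end{problem}

\begin{theorem}[Dinur--Guruswami--Khot--Regev \cite{DGKR}]\label{thm:dgkr}
For all $K\ge3$ and sufficiently small $\varepsilon>0$, Problem~\ref{prob:cover} is NP-hard with $s=1$ and $\beta=\frac1{K-1}+\varepsilon$.
\end{theorem}

\begin{theorem}[Guruswami--Lee \cite{GL}]\label{thm:gl}
For all $Q,k\ge2$ and $\varepsilon>0$, it is NP-hard to distinguish $Qk$-uniform hypergraphs that have a $k$-coloring in which every edge contains every color at least $Q-1$ times from those that have no independent set containing an $\varepsilon$ fraction of the vertices.
\end{theorem}

Weighted versions of these statements yield the unweighted ones by the usual cloning of vertices. Taking the $j$ smallest color classes in Theorem~\ref{thm:gl} shows that, for $1\le j<k$ and small $\varepsilon$, Problem~\ref{prob:cover} is NP-hard with
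\begin{equation}\label{eq:params}
K=Qk,\qquad s=j(Q-1),\qquad\beta=j/k .
\end{equation}
We may assume that no vertex is isolated. Deleting isolated vertices preserves the coloring and the \textsc{no} condition, and it changes the fraction in Theorem~\ref{thm:dgkr} arbitrarily little once $\varepsilon$ is small. (An instance with more than $\varepsilon N$ isolated vertices is not a \textsc{no} instance.) We may also assume $N\ge K/\varepsilon$. Throughout, $M$ is a fixed integer with $e^{-M/(K+1)}\le\varepsilon$.

In our reduction each vertex becomes a rank-$1$ term, and each edge becomes a mode in which something must be given up. A subspace can evade the choice of a vertex by giving up a little of each. Repeating the mode $M$ times makes these partial losses accumulate.

\begin{lemma}\label{lem:tucker}
From an instance of Problem~\ref{prob:cover} one can construct in polynomial time a tensor $\cA$, with $K+1$ coordinates in each mode and $N$ nonzero entries, all equal to $1$, such that in the Tucker format
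\[
\textsc{yes}\ \Rightarrow\ E_{K+1-s}(\cA)\le\beta N,\qquad
\textsc{no}\ \Rightarrow\ E_{K}(\cA)\ge(1-\varepsilon)^2N .
\]
\end{lemma}

\begin{proof}
Order the vertices of each edge $e$. Let $\ell_e(v)\in\{1,\dots,K\}$ be the position of $v$ in $e$, and set $\ell_e(v)=0$ if $v\notin e$. For each edge $e$ and each $t=1,\dots,M$, create a pair of modes with basis $\be_0,\dots,\be_K$. Define
\[
\cA=\sum_v\cA^v,\qquad \cA^v=\bigotimes_{e,t}\bigl(\be_{\ell_e(v)}\otimes\be_{\ell_e(v)}\bigr).
\]
As no vertex is isolated, the list $(\ell_e(v))_e$ determines $v$. In particular the $\cA^v$ are orthonormal.

If $C$ is an $s$-cover, then $\sum_{v\notin C}\cA^v$ uses at most $K+1-s$ coordinates in each mode, and its squared distance from $\cA$ is $|C|$.

Now let $\cB$ have Tucker ranks at most $K$. In the first mode of the pair $(e,t)$, choose a unit vector $\mathbf q_{e,t}$ orthogonal to the column space of that unfolding of $\cB$. Let $P$ be the orthogonal projection that acts as $I-\mathbf q_{e,t}\mathbf q_{e,t}^\top$ on the first mode of each pair and as the identity on the second. Then $P\cB=\cB$. The second modes determine $v$, so the tensors $(I-P)\cA^v$ are mutually orthogonal, and
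\[
\|\cA-\cB\|^2\ge\|(I-P)\cA\|^2=\sum_v(1-p_v),\qquad p_v=\prod_{e,t}\bigl(1-\mathbf q_{e,t}(\ell_e(v))^2\bigr).
\]
Let $C=\{v:p_v\le\varepsilon\}$. For each edge $e$, some label $i\in\{0,\dots,K\}$ satisfies $\sum_t\mathbf q_{e,t}(i)^2\ge M/(K+1)$. Every $v$ with $\ell_e(v)=i$ then has $p_v\le e^{-M/(K+1)}$ and lies in $C$. If $i=0$ for some edge, then $|C|\ge N-K\ge(1-\varepsilon)N$. Otherwise $C$ is a cover, and in the \textsc{no} case again $|C|\ge(1-\varepsilon)N$. The squared error is at least $(1-\varepsilon)|C|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold} for the Tucker format]
Let $\gamma<c/(c-1)$. Choose positive integers $j<k$ with $1-1/c<j/k<1/\gamma$. Then $c(k-j)<k$, so for all large $Q$ the parameters \eqref{eq:params} satisfy
\begin{equation}\label{eq:room}
c\,(K+1-s)\le K-1 .
\end{equation}
Fix such a $Q$, and choose $\varepsilon$ so small that $(1-\varepsilon)^2>\gamma\beta$. Apply Lemma~\ref{lem:tucker} with $r=K+1-s$ and $\tau=\beta N$. A \textsc{yes} instance has $E_r(\cA)\le\tau$, and a \textsc{no} instance has $E_{\lfloor cr\rfloor}(\cA)\ge E_K(\cA)>\gamma\tau$.
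\end{proof}

\section{Tensor-train approximation below the threshold is NP-hard}\label{sec:train}

The preceding construction does not work for trains, since every vertex contributes to the rank of every unfolding. We restore the role of the edge by making its vertices contribute much more than the others.

\begin{lemma}\label{lem:train}
Let $\mu=N^2$. From an instance of Problem~\ref{prob:cover} one can construct in polynomial time a rational tensor $\cA$ in train form such that in the tensor-train format
\[
\textsc{yes}\ \Rightarrow\ E_{(K+1-s)\mu}(\cA)\le\beta N,\qquad
\textsc{no}\ \Rightarrow\ E_{(K-1)\mu}(\cA)\ge(1-\varepsilon)^2N .
\]
\end{lemma}

\begin{proof}
List the edges as $e_1,\dots,e_h$, with each edge appearing $M$ times. For $g=1,\dots,h$, modes $2g-1$ and $2g$ have the same index set. It is a disjoint union of blocks $J_{g,v}$, one for each vertex, of size $\mu$ if $v\in e_g$ and size $1$ otherwise. Define
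\[
\Phi_{g,v}=|J_{g,v}|^{-1/2}\sum_{b\in J_{g,v}}\be_b\otimes\be_b,\qquad
\cA^v=\Phi_{1,v}\otimes\dots\otimes\Phi_{h,v},\qquad \cA=\sum_v\cA^v .
\]
The $\cA^v$ are rational and orthonormal. Each is a train with inner dimensions at most $\mu$, so $\cA$ has a train form of polynomial size.

Let $C$ be an $s$-cover. The tensor $\sum_{v\notin C}\cA^v$ has squared distance $|C|$ from $\cA$. Its rank at $\{1,\dots,2g\}$ is at most $N$, and its rank at $\{1,\dots,2g-1\}$ is at most $(K-s)\mu+N\le(K+1-s)\mu$.

Now let $\cB$ have tensor-train ranks at most $(K-1)\mu$. Let $P_g$ be the orthogonal projection onto the column space of its unfolding at $\{1,\dots,2g-1\}$, extended by the identity to further modes when needed. These column spaces are nested, so $P_g=P_gP_{g-1}$, where $P_0=I$. Put $p_{g,v}=\|P_g\cA^v\|^2$. Then $p_{0,v}=1$, and $p_{g,v}$ is nonincreasing in $g$.

Fix $g$. For $v\in e_g$, write
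\[
P_{g-1}(\Phi_{1,v}\otimes\dots\otimes\Phi_{g-1,v})=\sqrt{p_{g-1,v}}\;\mathbf y_v
\]
with $\mathbf y_v$ a unit vector in the first $2g-2$ modes. Since $P_g$ does not act on mode $2g$,
\[
p_{g,v}=p_{g-1,v}\,t_{g,v},\qquad t_{g,v}=\frac1\mu\sum_{b\in J_{g,v}}\|P_g(\mathbf y_v\otimes\be_b)\|^2\in[0,1].
\]
The $K\mu$ vectors $\mathbf y_v\otimes\be_b$ are orthonormal, and $P_g$ has rank at most $(K-1)\mu$ on the first $2g-1$ modes. Therefore $\sum_{v\in e_g}(1-t_{g,v})\ge1$.

Sum this inequality over the $M$ occurrences of an edge. Some vertex $v$ of the edge receives a total of at least $M/K$, and so $p_{h,v}\le e^{-M/K}\le\varepsilon$. Thus $C=\{v:p_{h,v}\le\varepsilon\}$ is a cover. Finally, $P_h\cB=\cB$, and $P_h$ does not act on the last mode, which determines $v$. In the \textsc{no} case,
\[
\|\cA-\cB\|^2\ge\|(I-P_h)\cA\|^2=\sum_v(1-p_{h,v})\ge(1-\varepsilon)|C|\ge(1-\varepsilon)^2N.\qedhere
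\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold} for the tensor-train format]
Use the same parameters as in the Tucker case, with $r=(K+1-s)\mu$. By \eqref{eq:room} we have $cr\le(K-1)\mu$, and Lemma~\ref{lem:train} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Given $\gamma$, choose a rational $c>1$ with $c/(c-1)>\gamma$. Since $E_r\ge E_{\lfloor cr\rfloor}$, the first claim follows from Theorem~\ref{thm:threshold}. For the second, combine Theorem~\ref{thm:dgkr} and Lemma~\ref{lem:tucker} with $K=r$ and $s=1$. The gap is $(1-\varepsilon)^2/(\frac1{r-1}+\varepsilon)$, which tends to $r-1$ as $\varepsilon\to0$.
\end{proof}

\section{HOSVD and TT-SVD are conditionally optimal in fixed order}\label{sec:fixed}

Consider a $D$-regular multigraph on a set $V$ of $n$ vertices, with random walk matrix $G$. For functions on $V$, write $\langle f,g\rangle=\avg_v f(v)g(v)$. The \emph{expansion} of $S\subseteq V$ is the probability that one step from a uniform vertex of $S$ leaves $S$.

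\begin{hypothesis}[Small-Set Expansion \cite{RS}]\label{hyp:sse}
For every $\eta>0$ there is a $\delta\in(0,\frac12]$ such that it is NP-hard to distinguish the following cases, given a regular multigraph with $\delta n$ an integer.
\begin{itemize}
\item[] \textsc{yes}: some set of $\delta n$ vertices has expansion at most $\eta$.
\item[] \textsc{no}: every set of $\delta n$ vertices has expansion at least $1-\eta$.
\end{itemize}
\end{hypothesis}

We may assume $\delta n\ge2$ and, by repeating edges, $D\ge\max(2,1/\eta)$. In the tensors below, every unfolding in the format has equal singular values and must lose a $\delta$ fraction of them. The losses can be made to coincide in the \textsc{yes} case and are nearly disjoint in the \textsc{no} case.

\begin{lemma}\label{lem:sse}
In the \textsc{no} case, if $a$ is a positive integer and $f,g:V\to[0,1]$ have averages at most $a\delta$, then $\langle f,Gg\rangle\le9a^2\eta\delta$.
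\end{lemma}

\begin{proof}
By bilinearity it suffices to treat indicators of sets of size at most $a\delta n$. Split each set into at most $3a$ parts of size at most $\lfloor\delta n/2\rfloor$. Any two parts $U,U'$ lie in a common set $S$ of size $\delta n$, and $\langle1_U,G1_{U'}\rangle\le\langle1_S,G1_S\rangle\le\eta\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed} for the tensor-train format]
Let $m=d-1$ and $r=(1-\delta)n$. Consider walks $v_1,\dots,v_m$, where $x_l$ denotes the directed edge taken from $v_{l-1}$ to $v_l$. Define
\[
\cA=\sum_{\text{walks}}\be_{v_1}\otimes\be_{x_2}\otimes\dots\otimes\be_{x_m}\otimes\be_{v_m}.
\]
In the \textsc{yes} case, with $S$ the poorly expanding set, keep only the walks that avoid $S$. The unfolding at $\{1,\dots,l\}$ is then a sum of rank-$1$ matrices indexed by $v_l\notin S$, so it has rank at most $r$. A walk that meets $S$ either starts in $S$ or enters it at some step. Hence $E_r(\cA)\le\delta(1+m\eta)\|\cA\|^2$.

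For the \textsc{no} case, define orthonormal families by
\[
L_1(v)=\be_v,\qquad L_l(v)=D^{-1/2}\sum_{x:u\to v}L_{l-1}(u)\otimes\be_x .
\]
Then $\cA/\|\cA\|=n^{-1/2}\sum_vL_m(v)\otimes\be_v$. Let $\cB$ have tensor-train ranks at most $r$, let $P_l$ project onto the column space of its unfolding at $\{1,\dots,l\}$, and put $k_l(v)=\|P_lL_l(v)\|^2$. Set $P_0=I$ and $k_0=1$. As in Section~\ref{sec:train}, $P_l=P_lP_{l-1}$ and
\[
\|\cA-\cB\|^2\ge(1-\avg k_m)\|\cA\|^2 .
\]
The vectors $P_{l-1}L_l(v)$, $v\in V$, are mutually orthogonal, as one sees from mode $l$, and their squared norms are $(Gk_{l-1})(v)$. Since $P_l$ has rank at most $r$, we get $k_l=t_l\cdot Gk_{l-1}$ for a function $t_l:V\to[0,1]$ with average at most $1-\delta$.

Choose $u_l$ with $0\le u_l\le1-t_l$ and average exactly $\delta$, and define
\[
f_0=0,\qquad 1-f_l=(1-u_l)(1-Gf_{l-1}).
\]
By induction, $0\le f_l\le1-k_l$ and
\[
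\avg f_l=\avg f_{l-1}+\delta-\langle u_l,Gf_{l-1}\rangle\le l\delta .
\]
Lemma~\ref{lem:sse} bounds each inner product by $9m^2\eta\delta$. Thus $E_r(\cA)\ge m\delta(1-9m^2\eta)\|\cA\|^2$. The ratio between the two cases tends to $m$ as $\eta\to0$.
\end{proof}

In the Tucker format no mode is free to record the edges. We compensate by lifting to a hypergraph in which two vertices have few common neighbors, so that only the diagonal entries of a projection matter.

A \emph{star} is a vertex $u$ together with an ordered list of $d$ edges leaving $u$, repetitions allowed. Number the stars $t=1,\dots,T$, where $T=nD^d$, and let $v_l(t)$ be the far end of the $l$th edge of star $t$. Take a prime $p$ with $6T^3<p\le12T^3$, and put $b_t=t+2Tt^2$. The differences $b_t-b_{t'}$ with $t\ne t'$ are nonzero and distinct modulo $p$. Indeed, a congruence between two of them is an equality of integers. Reduction modulo $2T$ then determines $t-t'$, after which $t+t'$ is determined as well.

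For a star $t$, $z\in\F_p$, and $x\in\F_p^2$, define a \emph{hyperedge} $h=(h_1,\dots,h_d)$ by
\[
h_l=\bigl(v_l(t),\;x+l\,\sigma_{t,z}\bigr)\in V\times\F_p^2,\qquad\sigma_{t,z}=(z,\;z^2+b_t).
\]
There are $N=np^2$ possible values of $h_l$, and each is taken by exactly $\Delta=D^dp$ triples $(t,z,x)$.

\begin{lemma}\label{lem:lift}
Let $l\ne j$.
\begin{enumerate}
\item[\upshape(i)] The coordinates $h_l$ and $h_j$ determine $(t,z,x)$.
\item[\upshape(ii)] Given $y$ and $y'$, at most $p$ pairs of distinct hyperedges $(h,h')$ have $h_l=y$, $h'_l=y'$, and $h_j=h'_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two coordinates determine $(l-j)\sigma_{t,z}$, hence $z$ and $b_t$, hence $t$ and $x$. This proves (i).

In (ii), the conditions fix $\kappa=\sigma_{t,z}-\sigma_{t',z'}$, and $x,x'$ are determined by $(t,z,t',z')$. If $\kappa_1\ne0$, then $z-z'=\kappa_1$, and each pair $(t,t')$ determines $z+z'$. This gives at most $T^2\le p$ solutions. If $\kappa_1=0$, then $z=z'$ and $b_t-b_{t'}=\kappa_2$. Here $t=t'$ would force $h=h'$, so $t\ne t'$ and the pair $(t,t')$ is unique. There are $p$ choices of $z$.
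\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed} for the Tucker format]
Let $\cA=\sum_h\be_{h_1}\otimes\dots\otimes\be_{h_d}$ and $r=(1-\delta)N$. By Lemma~\ref{lem:lift}(i) the entries are $0$ or $1$, and $\|\cA\|^2=N\Delta$.

In the \textsc{yes} case, delete the coordinates in $S\times\F_p^2$ from every mode. A star with an end in $S$ either has its center in $S$ or has an edge entering $S$. Hence $E_r(\cA)\le\delta(1+d\eta)\|\cA\|^2$.

In the \textsc{no} case, let $\cB$ have Tucker ranks at most $r$. In each mode $l$, choose an orthogonal projection $Q_l$ of rank $\delta N$ that annihilates $\cB$. Write $[Y]=\langle\cA,Y\cA\rangle/\|\cA\|^2$, with the Frobenius inner product. The $Q_l$ commute, so Bonferroni's inequality gives
\begin{equation}\label{eq:bonf}
\frac{\|\cA-\cB\|^2}{\|\cA\|^2}\ge\Bigl[I-\prod_l(I-Q_l)\Bigr]\ge\sum_l[Q_l]-\sum_{l<l'}[Q_lQ_{l'}].
\end{equation}
Hyperedges that agree outside one mode are equal, so $[Q_l]=\Delta\tr Q_l/(N\Delta)=\delta$. Next,
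\[
[Q_lQ_{l'}]=\frac1{N\Delta}\sum Q_l(h_l,h'_l)\,Q_{l'}(h_{l'},h'_{l'}),
\]
where the sum runs over pairs $(h,h')$ that agree outside the modes $l$ and $l'$. Such pairs agree in some mode, as $d\ge3$. By Cauchy--Schwarz and Lemma~\ref{lem:lift}(ii), the terms with $h\ne h'$ contribute at most
\[
\frac{p\,\|Q_l\|\,\|Q_{l'}\|}{N\Delta}=\frac{\delta}{D^d}\le\eta\delta .
\]

For the terms with $h=h'$, let $f$ and $g$ be the diagonals of $Q_l$ and $Q_{l'}$. They are functions from $V\times\F_p^2$ to $[0,1]$ with average $\delta$, and the terms in question contribute
\[
\avg_{t,z,x}\;f\bigl(v_l(t),x+l\sigma_{t,z}\bigr)\,g\bigl(v_{l'}(t),x+l'\sigma_{t,z}\bigr).
\]
Expand $f$ and $g$ in characters of $\F_p^2$. The trivial character contributes $\langle G\bar f,G\bar g\rangle=\langle\bar f,G(G\bar g)\rangle$, where bars denote averages over $\F_p^2$. This is at most $9\eta\delta$ by Lemma~\ref{lem:sse}. For a nontrivial character $\chi$, the average of $\chi((l-l')\sigma_{t,z})$ over $z$ is zero or a normalized quadratic Gauss sum, of modulus $p^{-1/2}$. By Cauchy--Schwarz and Parseval, these characters together contribute at most
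\[
p^{-1/2}(\avg f^2)^{1/2}(\avg g^2)^{1/2}\le p^{-1/2}\delta\le\eta\delta .
\]
Thus $[Q_lQ_{l'}]\le11\eta\delta$, and \eqref{eq:bonf} gives $E_r(\cA)\ge d\delta(1-6d\eta)\|\cA\|^2$. The ratio between the two cases tends to $d$ as $\eta\to0$. For fixed $d$, both reductions in this section produce dense tensors of polynomial size.
\end{proof}

\section{Open problems}

The first question is whether the one conditional result can be made unconditional.

\begin{problem}
Is it NP-hard to approximate the optimal Tucker error of a $3$-tensor within a factor smaller than $3$? Or would such hardness imply Hypothesis~\ref{hyp:sse}?
\end{problem}

The ranks in Lemma~\ref{lem:train} grow with the instance, while those in Lemma~\ref{lem:tucker} are constant. The two formats may really differ here.

\begin{problem}
For fixed $r$ and unbounded order, does tensor-train approximation with ranks exactly $r$ have a polynomial-time approximation scheme? In the Tucker format, where between $r-1$ and $r+1$ is the best factor?
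\end{problem}

Lemma~\ref{lem:step} uses the fact that no later unfolding splits the modes just treated. This fails for networks with cycles.

\begin{problem}
Is there a polynomial-time algorithm for tensor rings whose error factor is independent of the order and whose ranks exceed the target by only a constant factor?
\end{problem}

\section{Conclusion}

Best Tucker and tensor-train approximations are NP-hard to compute, but the price of that hardness does not have to grow with the order. A user who allows ranks $c$ times larger pays the factor $c/(c-1)$ in squared error, and no efficient method can promise less on all inputs unless $\mathit{P}=\mathit{NP}$. The algorithm that meets this bound uses the same kind of sweep as the ones already in use, with the retained singular vectors rescaled at each step.

\end{document}
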